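# Lorenz links and T-links have a unique minimal braid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Birman and Kofman proved that the Lorenz link and the T-link with the same parameters coincide. We determine when a Lorenz link and a T-link with *arbitrary* parameters coincide: exactly when two explicit braids are conjugate. More strongly, the closure of a positive $n$-braid containing a full twist has only one $n$-braid representative up to conjugacy. This proves Conjecture 1 of Birman and Kofman.

## 1. Known results and new results

Links are oriented. We use the usual sign convention for crossings. The source paper [BK] uses the mirror convention, which affects nothing below.

Put $\delta_k=\sigma_1\cdots\sigma_{k-1}$, and let $\Delta^2=\delta_n^n\in B_n$ be the full twist. A braid is *twist positive* if it equals $\Delta^2\alpha$ for a positive, possibly empty, word $\alpha$.

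A *Lorenz vector* is a sequence $\mathbf d=(d_1,\dots,d_p)$ with $2\le d_1\le\dots\le d_{p-1}=d_p$. It defines a Lorenz link $\mathcal L(\mathbf d)$ and a T-link $T(\mathbf d)$, the closure of $\delta_{d_1}\cdots\delta_{d_p}$. Set
$$t=\#\{i: i+d_i>p\},\qquad \bar d_j=\#\{i:d_i>d_p-j\},\qquad \bar\delta_k=\sigma_{t-1}\cdots\sigma_{t-k+1},$$
$$\mathbb M(\mathbf d)=\Delta^2\prod_{j=1}^{p-t}\delta_{d_j}\prod_{j=1}^{d_p-t}\bar\delta_{\bar d_j}\in B_t .$$

### Previously known

The main theorem of [BK] says that $\mathcal L(\mathbf d)=T(\mathbf d)$. This link is the closure of $\mathbb M(\mathbf d)$ (Birman–Williams; see [BK, §4]), and its braid index is $t$ (Franks–Williams).

Different vectors often give the same link. Corollaries 3 and 4 of [BK] give some coincidences, and Conjecture 1 there asserts that all $t$-braid representatives of a Lorenz link are conjugate. I know of this uniqueness in the following cases:

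- torus links (Schubert, as quoted in [BK]);
- braid index at most 3 (Birman–Menasco);
- braids whose Dehornoy floor exceeds a non-explicit constant depending on the number of strands (Malyutin–Netsvetaev, using Birman–Menasco's Markov theorem without stabilization).

Later work treats geometric types, satellites and further parametrizations (de Paiva, de Paiva–Purcell, Ito), and Alexander polynomials (Dehornoy, Krishna–Morton). To my knowledge it settles neither the conjecture nor the question of which vectors give the same link. The literature is cited from memory.

### New results

**Theorem 1.** Let $\mathbf d,\mathbf d'$ be Lorenz vectors with trip numbers $t,t'$.

(a) The Lorenz link $\mathcal L(\mathbf d)$ is isotopic to the T-link $T(\mathbf d')$ if and only if $t=t'$ and $\mathbb M(\mathbf d)$ is conjugate to $\mathbb M(\mathbf d')$.

(b) Every $t$-braid with closure $\mathcal L(\mathbf d)$ is conjugate to $\mathbb M(\mathbf d)$.

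The theorem of [BK], which we use, is the case $\mathbf d=\mathbf d'$ of (a). Part (b) is their conjecture. Given the results quoted above, both parts follow from the next theorem.

**Theorem 2.** Let $\beta\in B_n$ be twist positive. Every $b\in B_n$ whose closure is isotopic to that of $\beta$ is conjugate to $\beta$.

There is no positivity assumption on $b$ and no hyperbolicity assumption on the link. A half twist would not suffice: $\Delta\sigma_2^2\sigma_1^3\sigma_2^4$ and $\Delta\sigma_2^3\sigma_1^2\sigma_2^4$ form one of Birman and Menasco's non-conjugate flype pairs in $B_3$.

The idea is to recover the braid axis from the link, as a shortest periodic orbit of its monodromy. Sections 2–4 treat twist positive $b$, which already proves Theorem 1(a). Sections 5–6 treat arbitrary $b$.

## 2. Conventions and standard facts

Write $S^3=(\mathbb C\times S^1)\cup A$. We use coordinates $(z,\tau)$ off the axis $A$, and $(\arg z,\ e^{i\tau}/|z|)$ near it. The planes $\tau=\text{const}$ are the *pages*.

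Let $e(b)$ denote exponent sum, and let $x\otimes y$ denote two braids placed side by side. The generators absent from a positive word cut it into *blocks*, each of which uses all of its own generators. A block may be a single strand.

We pass freely between the smooth and tame topological categories in dimension three. We use the following facts.

**F1.** A twist positive $n$-braid has closure of braid index $n$ (Franks–Williams). Braids of minimal index with the same closure have the same exponent sum (Dynnikov–Prasolov; LaFountain–Menasco).

**F2.** If an $m$-braid $y$ closes to the unknot, then $|e(y)|\le m-1$ (Bennequin). The closure of a one-block positive $n$-braid $\beta$ is fibred, with fibre of Euler characteristic $n-e(\beta)$ (Stallings).

**F3.** Two braids are conjugate if the oriented pairs (closure, axis) are isotopic (Artin; Morton).

**F4.** Two fibrations of a link exterior over $S^1$ in the same cohomology class are isotopic. Disjoint incompressible tori can be isotoped to be transverse to the fibres (Waldhausen; Roussarie; Thurston).

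Let $L$ be a fibred link with exterior $E$, fibration $\theta:E\to\mathbb R/2\pi\mathbb Z$ and fibre $F$. Thus $\int_\gamma d\theta=2\pi\operatorname{lk}(\gamma,L)$ for every loop $\gamma$ in $E$.

A *monodromy flow* is a continuous flow $\phi^u$ on $E$ with $\theta(\phi^u x)=\theta(x)+u$. Let $h:F\to F$ be its return map. Each fixed point of $h^n$ determines a closed trajectory of duration $2\pi n$, possibly multiply covered. We call this an *$n$-loop*.

Any two monodromy flows are joined by a continuous family. Indeed, after cutting along $F$, they differ by a path $(g_u)$ of homeomorphisms of $F$ with $g_0=\mathrm{id}$, and we may use $(g_{su})$ for $0\le s\le1$. For such a family, the set
$$Z=\{(x,s)\in F\times[0,1]:h_s^n(x)=x\}$$
is compact. Homotopy invariance of the fixed point index gives the following.

**F5.** If $Z'$ is open and closed in $Z$, then the index of $h_s^n$ on the slice $Z'_s$ is independent of $s$. In particular, the total index of the $n$-loops in a given free homotopy class does not depend on the monodromy flow.

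From now on $n\ge2$, the word $\alpha$ is positive with $r$ blocks, and $\beta=\Delta^2\alpha\in B_n$ has closure $L$ and axis $A$.

## 3. A model for the monodromy

The first lemma goes back to Rudolph and Bode.

**Lemma 3.** A one-block positive $m$-braid is traced, up to conjugacy, by the roots of a smooth loop $p_\tau$ of monic polynomials such that $\partial_\tau\arg p_\tau>0$ at every critical point of $p_\tau$.

*Proof.* For $m=1$ take $p_\tau(z)=z$. Otherwise consider monic polynomials with root sum zero and distinct critical points $z_j$. The critical values $v_1,\dots,v_{m-1}$ are local coordinates, because their derivative $\dot p\mapsto(\dot p(z_j))_j$ is an isomorphism by Lagrange interpolation.

The set $\mathcal R$ of such polynomials with distinct real roots is contractible, and each $\arg v_j$ is constant on it.

Take a real-rooted polynomial in which only the $i$-th and $(i+1)$-st roots coincide. Start at a nearby point of $\mathcal R$, and move $v_i$ once counterclockwise around $0$, keeping the other critical values fixed. The two close roots make a positive half turn, so this loop traces $\sigma_i$.

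Joining these loops by paths in $\mathcal R$ realizes the given word. Each $\arg v_j$ is nondecreasing, with total increase $2\pi k_j$, where $k_j\ge1$ is the number of letters $\sigma_j$. Replace $\arg v_j$ by $(1-\varepsilon)\arg v_j+\varepsilon k_j\tau$. For small $\varepsilon>0$ this lifts to a nearby loop of polynomials with the required property. ∎

**Proposition 4.** The link $L$ has a monodromy flow with these properties.

1. It has $n$-loops, and all of them are embedded and isotopic to $A$ in $E$.
2. Each component of $\operatorname{Fix}(h^n)$ has index $1$ if $r=1$, and index at most $0$ if $r\ge2$.

*Proof.* Use the rotating coordinate $\zeta=e^{-i\tau}z$. Drawing $\alpha$ in this coordinate produces $\beta$. The field $H=\partial_\tau$, taken at fixed $\zeta$, extends over $A$ as the Hopf flow. Its orbit space is the $\zeta$-sphere, and $A$ is the orbit over $\infty$.

*One block.* Let the $i$-th block have $n_i$ strands, and take $p_\tau$ from Lemma 3. Remove the tubular neighbourhood $\{|p_\tau(\zeta)|<\rho\}$ of its closure, with $\rho$ small. Choose $R$ large. Put $\vartheta_i=\arg p_\tau(\zeta)$ for $|\zeta|\le R$, and
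$$\vartheta_i=n_i\arg\zeta+\kappa(|\zeta|)\operatorname{Im}\log\big(p_\tau(\zeta)/\zeta^{n_i}\big)\qquad(|\zeta|\ge R).$$
Here the cutoff $\kappa$ equals $1$ near $R$ and $0$ beyond $2R$. The angular derivative of $\vartheta_i$ is positive for $|\zeta|\ge R$.

There is a field $V_i$ tangent to the pages such that $H+V_i$ is tangent to the boundary and
$$d\vartheta_i(H+V_i)>0\quad\text{for }|\zeta|<3R. \tag{1}$$
These conditions are convex, so it suffices to meet them locally. Near a critical point of $p_\tau$, take $V_i=0$ and use Lemma 3. Elsewhere $d\vartheta_i$ is nonzero on the pages, and also on their boundary circles, so a suitable $V_i$ exists.

Near and beyond $|\zeta|=3R$ we may take $V_i=\psi(|\zeta|)\,\partial_{\arg\zeta}$, with $\psi$ positive before $3R$ and zero from $3R$ on.

*Assembly.* Translate the blocks so that their open discs $U_i$ of radius $3R$ are far apart. Put
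$$X=H+\sum_iV_i,\qquad \theta=n\tau+\sum_i\vartheta_i .$$
On $U_i$, each $\vartheta_j$ with $j\ne i$ is independent of $\tau$ and has arbitrarily small derivative. Hence $d\theta(X)>0$ there. Outside the discs, $d\theta(X)=n$.

Near $\zeta=\infty$, the difference $\sum\vartheta_i-n\arg\zeta$ is a real function of $\zeta$ alone. Cutting it off does not change $d\theta(X)$, and makes $\theta=n\arg z$ near $A$. Thus $\theta$ extends to a fibration of $E$ with degree one on meridians, and a rescaling of $X$ is a monodromy flow.

*Closed orbits.* A closed orbit $\gamma\subset U_i\times S^1$ making $m\ge1$ turns in $\tau$ satisfies, by (1),
$$\operatorname{lk}(\gamma,L)=nm+\frac1{2\pi}\int_\gamma d\vartheta_i>n .$$
The remaining orbits are the Hopf fibres over the connected surface $S=S^2\setminus\bigcup U_i$. They link $L$ exactly $n$ times and are isotopic to $A$. This proves the first assertion.

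It also shows that $\operatorname{Fix}(h^n)$ is an $n$-fold cover of $S$. Just inside $\partial U_i\times S^1$, the flow preserves concentric tori. So each component $G$ of $\operatorname{Fix}(h^n)$ has an invariant collared neighbourhood on which $h^n$ is homotopic to the identity. Its index is therefore $\chi(G)$. Since $\chi(S)=2-r$, the second assertion follows. ∎

For knots, the Lefschetz formula turns this proposition into Krishna and Morton's theorem that the Alexander polynomial begins $1-x+x^n$. We need the isotopy class of the orbit as well as its period.

## 4. The axis persists

**Lemma 5.** No solid torus $V\subset S^3\setminus L$ contains $A$ in its interior with winding number $m\ge2$.

*Proof.* Suppose $V$ exists. Since $A$ is unknotted and has nonzero winding number, $V$ is unknotted. Its exterior $W$ is an unknotted solid torus containing $L$, whose suitably oriented core links $A$ exactly $m$ times.

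Every component of $L$ links $A$, so it has nonzero winding number in $W$. Hence $\partial W$ is incompressible in the exterior of $L\cup A$. By F4, make it transverse to the pages. Then $W$ meets each page in $m$ meridian discs, and its core is the closure of an $m$-braid $y$.

Choose $N\ge1$ so that $y^N$ and $\beta^N$ are pure. In the $N$-fold cover of $\mathbb C\times S^1$, the solid torus $W$ lifts to $m$ disjoint tubes. Each tube contains one strand of $y^N$ and at least one strand of $\beta^N$. These are homotopic as sections of the tube.

Any two strands of $\beta^N=\Delta^{2N}\alpha^N$ wind around each other at least $N$ times. The same is therefore true of $y^N$. Consequently
$$e(y)\ge m(m-1)>m-1,$$
contradicting F2. ∎

The next proof uses the continuation method of Asimov and Franks.

**Proposition 6.** If $r=1$, every monodromy flow of $L$ has an embedded $n$-loop isotopic to $A$ in $S^3\setminus L$.

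*Proof.* Join the flow of Proposition 4, at $s=0$, to the given flow, at $s=1$. Let $Z_A\subset Z$ consist of the points whose $n$-loop is embedded and isotopic to $A$ in $S^3\setminus L$.

An embedded $n$-loop meets each fibre in $n$ distinct points. Nearby $n$-loops meet each fibre in $n$ nearby points, so they are embedded and isotopic to it. Thus $Z_A$ is open in $Z$, and it contains every limit point whose loop is embedded.

Suppose the loop of a limit point is not embedded. Then it covers a closed orbit $Q$ some number $m\ge2$ of times. Nearby loops from $Z_A$ lie in a tubular neighbourhood of $Q$ with winding number $m$. By isotopy extension, this contradicts Lemma 5. So $Z_A$ is closed.

By Proposition 4, the index of $Z_A$ at $s=0$ is positive. By F5, its slice at $s=1$ is nonempty. ∎

**Lemma 7.** Suppose $\Delta^2(x_1\otimes x_2)\in B_n$ has closure $L$. Then $\alpha$ is conjugate to $\alpha_1\otimes\alpha_2$, where $\alpha_i$ is a positive word on as many strands as $x_i$, and $\Delta^2\alpha_i$ and $\Delta^2x_i$ have isotopic closures.

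*Proof.* Deleting strands preserves twist positivity. By F1, a component $K$ occupying $n_K$ strands of $\beta$ has braid index $n_K$. Since $\sum n_K=n$, it occupies exactly $n_K$ strands in every $n$-braid representing $L$.

Let $L_i$ be the sublink coming from $x_i$. For $K\subset L_1$ and $K'\subset L_2$, the given braid shows that $\operatorname{lk}(K,K')=n_Kn_{K'}$. The braid $\beta$ gives
$$\operatorname{lk}(K,K')=n_Kn_{K'}+\tfrac12\#\{\text{crossings of }\alpha\text{ between }K\text{ and }K'\}.$$
So $\alpha$ has no crossing between $L_1$ and $L_2$. Each block has connected closed diagram, and therefore lies in one $L_i$. Reordering blocks is a conjugation, which gives the required form. ∎

**Proof of Theorem 2 for twist positive $b=\Delta^2\alpha'$.** Induct on the number of strands. If $\alpha$ or $\alpha'$ has several blocks, use Lemma 7, the induction hypothesis, and the centrality of full twists.

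Otherwise let $A'$ be the axis of $b$. After an isotopy, the two links, their exteriors and their fibrations coincide, by F4. Apply Proposition 6 to the model flow of $b$. It has an $n$-loop isotopic to $A$. By Proposition 4, all its $n$-loops are isotopic to $A'$. Now F3 applies. ∎

This completes the proof of Theorem 1(a).

## 5. Every minimal braid is sufficiently twisted

Now let $n\ge3$, and let $b\in B_n$ be any braid with closure $L$. By F1, $e(b)=e(\beta)$.

A braid is *$\sigma_1$-negative* if it has a word containing $\sigma_1^{-1}$ but not $\sigma_1$. The use of cobordisms in the next lemma is inspired by work of Feller–Krcatovich and Feller–Hubbard on the Upsilon invariant. Our obstruction is the symplectic Thom theorem of Ozsváth and Szabó, which implies that a smooth connected curve in a complex projective surface minimizes genus in its homology class.

**Lemma 8.** No conjugate of $\Delta^{-2}b$ is $\sigma_1$-negative.

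*Proof.* Suppose otherwise. Inserting a positive generator into a word changes its closure by one saddle move. Let $P=\langle\sigma_2,\dots,\sigma_{n-1}\rangle$. By insertions and conjugation, change $b$ into $\Delta^2\sigma_1^{-1}u$ with $u\in P$.

We have $\Delta^2=u_1\sigma_1u_2\sigma_1$, where $u_1\in P$ is the full twist on the last $n-1$ strands and $u_2=\sigma_2\cdots\sigma_{n-1}^2\cdots\sigma_2\in P$. So our braid is conjugate to $\sigma_1u'$ with $u'\in P$. Further insertions give
$$b_1=\sigma_1(\sigma_2\cdots\sigma_{n-1})^N,$$
where we may take $N>n$ and $\gcd(N,n-1)=1$. Its closure is the torus knot $T(n-1,N)$, whose Milnor fibre has Euler characteristic $n-e(b_1)$.

Also, $\beta$ is obtained from $\Delta^2$ by insertions. Since $e(b)=e(\beta)$, we obtain a cobordism from $T(n,n)$ through $L$ to $T(n-1,N)$ consisting of $e(b_1)-n(n-1)$ saddles.

In $\mathbb P^1\times\mathbb P^1$, perturb the curve $y^{n-1}=x^N$ to a smooth connected curve $C$. Its class is $Nf+(n-1)f'$, where $f,f'$ are the two rulings. It meets a small ball around the origin in the Milnor fibre.

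Replace that Milnor fibre by the cobordism, together with $n$ complex discs through the origin bounded by $T(n,n)$. Blow up the origin, with exceptional class $\mathcal E$. We obtain a connected embedded surface $\Sigma$ in the class $\xi=[C]-n\mathcal E$, with
$$-\chi(\Sigma)=-\chi(C)-n(n-1)=\xi^2+\mathcal K\cdot\xi .$$
Here $\mathcal K$ is the canonical class of the blow-up.

The class $\ell=f-\mathcal E$ is represented by a sphere of square $-1$, and $\xi\cdot\ell=-1$. Reflection in this sphere is realized by a diffeomorphism. It carries $\Sigma$ to a surface in the class
$$\xi'=\xi-2\ell=(N-2)f+(n-1)f'-(n-2)\mathcal E .$$
The curves $\mathcal E$, $f-\mathcal E$, $f'-\mathcal E$ generate the cone of curves of this toric surface. Their intersections with $\xi'$ are $n-2$, $1$ and $N-n$, all positive. So $\xi'$ is very ample and contains a smooth connected curve.

Now $\xi'^2=\xi^2$ and $\mathcal K\cdot\xi'=\mathcal K\cdot\xi+2$. By adjunction, this curve has genus $g(\Sigma)+1$, contradicting the symplectic Thom theorem. ∎

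Put a braid $x$ in Nielsen–Thurston form on the $n$-holed disc $D$. Its *outer piece* $D_0$ is the piece adjacent to the outer boundary circle $\partial_0D$. It has negative Euler characteristic, and the map on it is periodic or pseudo-Anosov.

The suspension flow has closed orbits on the boundary torus around the axis. If these run $a$ times along the axis and $q>0$ times around it, with $\gcd(a,q)=1$, then the *fractional Dehn twist coefficient* is $c(x)=a/q$. We have $c(\Delta^2x)=c(x)+1$.

For arcs starting at a base point on $\partial_0D$, write $\eta<\eta'$ if $\eta$ lies to the left of $\eta'$. Braids preserve this order. We use two facts.

- A braid is $\sigma_1$-negative exactly when it moves the standard arc to the first puncture to the left (Fenn–Greene–Rolfsen–Rourke–Wiest).
- If $c(x)<0$, or if $c(x)=0$ and the outer piece is pseudo-Anosov, then a positive power of $x$ moves some essential proper arc of $D_0$ starting on $\partial_0D$ to the left ([HKM, §3], applied to $D_0$).

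**Lemma 9.** Either $c(b)>1$, or $\Delta^{-2}b$ is conjugate to a juxtaposition $x_1\otimes x_2$ of braids on fewer strands.

*Proof.* Put $x=\Delta^{-2}b$. The braid group acts transitively on simple arcs from the base point to a puncture. By Lemma 8, $x$ moves no such arc to the left, and hence neither does any positive power of $x$.

Suppose the second fact supplies a power $y$ and an arc $\eta$ with $y(\eta)<\eta$. There are two cases.

If $\eta$ ends on an inner boundary circle of $D_0$, then the lifts of $\eta$ and $y(\eta)$ end on different boundary lines of the universal cover of $D_0$. Otherwise $\eta$ would be invariant up to sliding its end, which is impossible when $c(x)\ne0$ or the piece is pseudo-Anosov. So an extension of $\eta$ to a puncture is also moved left, a contradiction.

If $\eta$ ends on $\partial_0D$, take geodesic representatives and follow $y(\eta)$ until it first meets $\eta$ again. This segment and a segment of $\eta$ bound a bigon with convex corners, which must contain a puncture. An arc $\eta'$ to that puncture inside the bigon satisfies $y(\eta)<\eta'<\eta$. Hence $y(\eta')<y(\eta)<\eta'$, again a contradiction.

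Thus either $c(x)>0$, or $c(x)=0$ and the outer piece is periodic. In the latter case $x$ is the identity on $D_0$. It is then supported in the holes of $D_0$, of which there are at least two, so it is conjugate to a juxtaposition. ∎

## 6. The second axis is a periodic orbit

We need four more published results.

**P1** (Ito–Kawamuro [IK]). Suppose $b\in B_n$ has $c(b)>1$, and its closure has a Seifert surface of Euler characteristic $n-e(b)$, so that the Bennequin inequality is sharp. Then $b$ is conjugate to a strongly quasipositive braid.

In particular, the closed braid bounds a Seifert surface tangent to the pages only at saddles where the two coorientations agree. (For an essential braid foliation with $e_-$ negative vertices and $h_-$ negative saddles, sharpness says $e_-=h_-$. Their estimate $c\le h_-/e_-$, valid when $e_->0$, forces both to vanish.)

**P2** (Nielsen theory; see Jiang–Guo). An interior periodic point of a pseudo-Anosov piece forms an essential fixed point class. Its suspended orbit is therefore freely homotopic to a closed trajectory in the suspension of any isotopic map.

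**P3** (Fried [Fr]). Consider a periodic or pseudo-Anosov suspension flow. An integral cohomology class that is positive on all closed orbits is represented by a fibration transverse to the flow. The new return map is again periodic or pseudo-Anosov, respectively.

**P4** (Fried; Gabai–Oertel; Fenley–Mosher). In a pseudo-Anosov mapping torus, a boundary torus can be collapsed to a $k$-pronged closed orbit along any slope meeting the stable-prong orbits $k\ge2$ times. Collapsing all boundary tori in this way gives a pseudo-Anosov flow on a closed manifold. The closed orbits of that flow have infinite order in $\pi_1$. In the universal cover, the stable half-leaves at a lifted closed orbit are properly embedded half-planes meeting only along that orbit.

**Proposition 10.** Suppose $c(b)>1$, and let $A'\subset E$ be the axis of $b$. After an isotopy, $A'$ is an $n$-loop of a monodromy flow of $L$ such that:

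1. its $n$ points in $F$ each have index $+1$ for $h^n$;
2. no other $n$-loop is freely homotopic to it.

*Proof.* **Step 1: the outer piece.** Let $Y_0$ be the mapping torus of the outer piece $D_0$ of $b$, and put $E_0=Y_0\cup N(A')\subset E$. Write $c(b)=a/q$ in lowest terms. Since $c(b)>1$, we have $a\ge2$.

Collapsing meridians of $A'$ turns the suspension flow into a flow $\phi$ on $E_0$ with $A'$ as a closed orbit. In the periodic case, $\phi$ is a Seifert fibration and $A'$ is an exceptional fibre of order $a$. In the pseudo-Anosov case, the number of stable prongs at $A'$ is a positive multiple of $a$, and the return map along $A'$ permutes them in cycles of length $a$.

The boundary of $E_0$ is incompressible in $E_0$. In the periodic case, $\chi(D_0)<0$ implies that $E_0$ has at least two boundary tori or at least two exceptional fibres, so it is not a solid torus. In the pseudo-Anosov case, a compressible boundary torus would give a solid torus summand. Its filling core would have finite order for all but one slope, contradicting P4.

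Each torus of $\partial E_0$ not in $\partial E$ bounds a solid torus in which a sublink of $L$ is braided. So it is incompressible on that side too. By F4, we may assume that $\theta$ restricts to a fibration of $E_0$. The components of its fibre $F_0$ are $\pi_1$-injective in $F$.

Steps 2 and 3 show that every closed orbit of $\phi$ links $L$ positively. In the periodic case this is immediate, since a regular fibre has linking number $an$. So assume for these two steps that the piece is pseudo-Anosov.

**Step 2: linking numbers are nonnegative.** By F1 and F2, $\chi(F)=n-e(b)$, so P1 applies. A partition of unity gives a vector field on the exterior of $L\cup A'$, tangent to the boundary, that is positively transverse both to the pages and to the surface from P1. Its closed orbits link $L$ nonnegatively. By P2, so do all closed orbits in the interior of $Y_0$.

A Markov partition codes the flow by a finite strongly connected directed graph. Give its edges weights so that $\int d\theta$ along an orbit segment equals the weight of its itinerary up to a uniformly bounded error. Every cycle has nonnegative weight, since one negative cycle would produce infinitely many closed orbits of negative linking number, including interior ones. Thus all closed orbits link $L$ nonnegatively.

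Every path decomposes into cycles and a path of bounded length. Hence there is a constant $C_0$ such that
$$\int d\theta\ge-C_0\quad\text{along every forward orbit segment.}\tag{2}$$

**Step 3: linking numbers are positive.** Suppose a closed orbit $\gamma$ has linking number zero. Lift $\theta$ to $\tilde\theta:\tilde E_0\to\mathbb R$ on the universal cover. It is bounded on a lift $\tilde\gamma$.

If $\gamma$ is interior, let $\Pi$ be the union of two stable half-leaves at $\tilde\gamma$. If $\gamma$ lies on the boundary, replace it by a parallel orbit where a stable prong ends, and let $\Pi$ be that lifted half-leaf.

By P4, the corresponding plane or half-plane is properly embedded in the cover of $E_0$ induced by the universal cover of a closed filling. Hence $\Pi$ is properly embedded in $\tilde E_0$. It therefore separates $\tilde E_0$ into two nonempty open flow-invariant sets.

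Every orbit in $\Pi$ is forward asymptotic to $\tilde\gamma$. By (2), $\tilde\theta\le C_1$ on $\Pi$ for some constant $C_1$. Since $\theta$ is a fibration, the set $\{\tilde\theta>C_1\}$ is connected, so it lies on one side of $\Pi$. On the other side, $\tilde\theta\le C_1$.

But the stable leaf of $A'$ is dense in $E_0$, so some lift of it meets that other side. Along its forward orbits $\tilde\theta\to+\infty$, because $\operatorname{lk}(A',L)=n>0$. This is a contradiction.

**Step 4: the monodromy.** Apply P3 on $Y_0$. The resulting fibres meet $\partial N(A')$ in meridians, so the fibration extends over $A'$. By F4, after isotopy and reparametrization, $\phi$ is a monodromy flow on $E_0$. Extend it to a monodromy flow on $E$, interpolating across collars of the tori as in Section 2.

At each $x\in A'\cap F$, the map $h^n$ is a rotation of order $a\ge2$, or it permutes the stable prongs in cycles of length $a$. In both cases the index is $+1$.

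Lift $h^n$ to a map of $\tilde F$ fixing a lift $\tilde x$. Let $\tilde F_0$ be the component over $F_0$ containing $\tilde x$. The lifted map fixes no other point of $\tilde F_0$ and preserves none of its boundary lines. In the periodic case this holds because it is a nontrivial rotation. In the pseudo-Anosov case, the stable rays from $\tilde x$ cut $\tilde F_0$ into sectors, and no ray or sector is preserved.

A fixed point outside $\tilde F_0$ would force the boundary line separating it from $\tilde x$ to be preserved. So $\tilde x$ is the only fixed point of this lift. Every $n$-loop freely homotopic to $A'$ yields a fixed point of this lift, and therefore is $A'$ itself. ∎

**Proof of Theorem 2.** Induct on $n$. For $n\le2$, a braid is determined by its exponent sum, so F1 suffices.

Let $n\ge3$. If $\Delta^{-2}b$ is conjugate to a juxtaposition, then Lemma 7 and induction finish the proof. Otherwise $c(b)>1$ by Lemma 9.

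Take the flow of Proposition 10. The free homotopy class of $A'$ has total index $n>0$. By F5, it has the same index for the flow of Proposition 4. This forces $r=1$.

By Proposition 4, the $n$-loops of that model flow are all isotopic to $A$, so $A'$ is freely homotopic to $A$. By Proposition 6, the flow of Proposition 10 has an $n$-loop isotopic to $A$. This loop is freely homotopic to $A'$, so it equals $A'$.

Thus $A$ and $A'$ are isotopic in $S^3\setminus L$. By F3, $b$ is conjugate to $\beta$. ∎

## 7. Consequences for T-links

**A complete invariant.** The finite set of positive braids conjugate to $\mathbb M(\mathbf d)$, together with $t$, is a complete invariant of $T(\mathbf d)$. Garside's algorithm computes it. Moreover, $T(\mathbf d)$ is invertible exactly when $\mathbb M(\mathbf d)$ is conjugate to the same word read backwards.

**Twisting preserves and reflects coincidences.** Let $\mathbf d^+$ be obtained from $\mathbf d$ by inserting $t$ further entries equal to $t$. The definitions show that the trip number is unchanged and that $\mathbb M(\mathbf d^+)=\Delta^2\mathbb M(\mathbf d)$. Since $\Delta^2$ is central,
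$$T(\mathbf d)\cong T(\mathbf d')\iff T(\mathbf d^+)\cong T(\mathbf d'^{\,+}).$$

**Elementary knot invariants.** Every conjugacy invariant of $\mathbb M(\mathbf d)$ is now a link invariant. For a knot, label the strands by $\mathbb Z/t$ in the order the knot traverses them. The signed number of crossings of $\Delta^{-2}\mathbb M$ between consecutively labelled strands is one such invariant.

For example, [BK] records Dehornoy's observation that $(4,4,5,7,7,7,7,7)$ and $(2,3,4,5,5,6,6,6,6,6)$ give knots with the same Jones polynomial but different volumes. Here $\Delta^{-2}\mathbb M$ equals $\delta_4^2\delta_5\bar\delta_5^2$ and $\delta_2\delta_3\delta_4\delta_5^2\bar\delta_5$, respectively. The counts are $8$ and $10$, which distinguishes the knots by hand.

## Principal references

- [BK] J. Birman, I. Kofman, *A new twist on Lorenz links*, J. Topol. 2 (2009).
- D. Asimov, J. Franks, *Unremovable closed orbits*, Lecture Notes in Math. 1007 (1983).
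- I. Dynnikov, M. Prasolov, *Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions*, Trans. Moscow Math. Soc. (2013).
- S. Fenley, L. Mosher, *Quasigeodesic flows in hyperbolic 3-manifolds*, Topology 40 (2001).
- R. Fenn, M. Greene, D. Rolfsen, C. Rourke, B. Wiest, *Ordering the braid groups*, Pacific J. Math. 191 (1999).
- J. Franks, R. Williams, *Braids and the Jones polynomial*, Trans. AMS 303 (1987).
- [Fr] D. Fried, *The geometry of cross sections to flows*, Topology 21 (1982); *Fibrations over $S^1$ with pseudo-Anosov monodromy*, Astérisque 66–67 (1979).
- D. Gabai, U. Oertel, *Essential laminations in 3-manifolds*, Ann. of Math. 130 (1989).
- [HKM] K. Honda, W. Kazez, G. Matić, *Right-veering diffeomorphisms of compact surfaces with boundary*, Invent. Math. 169 (2007).
- [IK] T. Ito, K. Kawamuro, *The defect of Bennequin–Eliashberg inequality and Bennequin surfaces*, Indiana Univ. Math. J. 68 (2019); *Essential open book foliations and fractional Dehn twist coefficient*, Geom. Dedicata 187 (2017).
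- B. Jiang, J. Guo, *Fixed points of surface diffeomorphisms*, Pacific J. Math. 160 (1993).
- P. Ozsváth, Z. Szabó, *The symplectic Thom conjecture*, Ann. of Math. 151 (2000).
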